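\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\FA}{FA}
\DeclareMathOperator{\pos}{pos}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{A classification of homological Dehn functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The homological Dehn function of a group measures how hard it is to fill
$1$-cycles by $2$-chains. We determine which functions occur for finitely
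presented groups. Up to equivalence, they are the linear function and the
superadditive functions that are at least quadratic and satisfy a weak
computability condition. All computable functions satisfy this condition, and so
do some noncomputable ones. For groups of type $FP_2$, every superadditive
function that is at least quadratic occurs, which answers questions of Brady,
Kropholler and Soroko. The examples are quotients of groups with quadratic
homological Dehn function by abelian normal subgroups of prescribed distortion.
\end{abstract}

\maketitle

\section{Introduction}

An isoperimetric inequality bounds the area needed to fill a closed curve in
terms of its length. In the Cayley complex of a finitely presented group $H$
there are two natural kinds of filling. Filling loops by disks gives the
\emph{homotopical Dehn function} $\delta_H$, and filling $1$-cycles by integral
$2$-chains gives the \emph{homological Dehn function} $\FA_H$. Both are
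invariants of $H$ up to an equivalence $\sim$ recalled in
Sec.~\ref{sec:prelims}, and the second makes sense for all groups of type $FP_2$.

The basic question about either invariant is which functions occur. For $\delta$
a great deal is known. A Dehn function is linear or at least quadratic, and the
exponents $\alpha$ for which $n^\alpha$ occurs are dense in $[2,\infty)$
\cite{BB}. Sapir, Birget and Rips \cite{SBR} realized a large class of functions
above $n^4$, and Olshanskii \cite{Ol18} a large class above $n^2$. These theorems
require the function to be quickly computable, and some such hypothesis is needed:
if $n^\alpha$ is a Dehn function, then $\alpha$ is computable in triply
exponential time \cite{SBR}. In particular, Gersten's question whether every
increasing computable function above $n^2$ is a Dehn function has a negative
answer \cite[\S1.2]{OS}.

Less is known about $\FA$. Abrams, Brady, Dani and Young \cite{ABDY} proved that
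it can differ from $\delta$, by constructing groups with $\FA_H\preceq n^5$ and
$\delta_H\succeq e^n$. Brady, Kropholler and Soroko \cite{BKS} developed the
theory for groups of type $FP_2$. They asked whether these groups have
uncountably many homological Dehn functions, and whether $n^\alpha$ occurs for
every $\alpha\ge2$.

In this paper we answer these questions and give a complete classification for
finitely presented groups. A function $f$ is \emph{superadditive} if
$f(m+n)\ge f(m)+f(n)$. Call $f:\N\to\N$ \emph{approximable} if there are a
computable function $(n,s)\mapsto f_s(n)\in\N$ and a constant $C$ such that, for
each $n$,
\begin{itemize}
\item $f_0(n)=0$, and $f_s(n)=f(n)$ for all sufficiently large $s$, and
\item $f_{s+1}(n)>f_s(n)$ for at most $2^{Cn}$ values of $s$.
\end{itemize}
Every computable function is approximable, however long it takes to compute.

\begin{theorem}\label{thm:fp}
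Up to equivalence, the homological Dehn functions of finitely presented groups
are exactly the linear function and the approximable superadditive functions
$f\succeq n^2$.
\end{theorem}

\begin{theorem}\label{thm:FP2}
Every superadditive function $f\succeq n^2$ is equivalent to the homological Dehn
function of a group of type $FP_2$. The set of $\alpha\ge1$ such that $n^\alpha$
is equivalent to the homological Dehn function of such a group is
$\{1\}\cup[2,\infty)$.
\end{theorem}

Thus the homological form of Gersten's question has a positive answer, subject to
the necessary condition of superadditivity. It also follows that the two Dehn
functions have different ranges.

\begin{corollary}\label{cor:different}
If $\alpha\ge2$ is the limit of a computable monotone sequence of rationals, then
there is a finitely presented group $H$ with $\FA_H\sim n^\alpha$. In particular,
there is a finitely presented group whose homological Dehn function is not
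equivalent to the homotopical Dehn function of any finitely presented group.
\end{corollary}

\begin{remark}
For each $f\succeq n^2$ in Theorem~\ref{thm:fp}, the group can be chosen to
contain any given finitely presented group, and hence to have unsolvable word
problem. For groups of type $FP_2$ we do not decide whether there are homological
Dehn functions that are neither linear nor $\succeq n^2$.
\end{remark}

Our lower bounds come from abelian extensions, in the manner of Baumslag, Miller
and Short \cite{BMS}. Most of the work goes into an embedding theorem which makes
all loops easy to fill while keeping a given abelian subgroup normal and
preserving its metric. A center-preserving version of Higman's embedding theorem,
with quadratic distortion, was proved by Osin and Ould Houcine \cite{OO}; to
prescribe $\FA$ exactly we can afford no distortion at all. We borrow two further
ideas. Relations between commuting copies of a group and their diagonal were used
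to kill homology by Baumslag, Dyer and Heller \cite{BDH}, and were recently
combined with ascending HNN extensions to improve finiteness properties
\cite{BM,OAI}. The connection between Thompson's group $F$ and endomorphisms that
are conjugate to their squares is due to Freyd and Heller \cite{FH}.

\section{Preliminaries}\label{sec:prelims}

We write $[x,y]=xyx^{-1}y^{-1}$, and $|g|_H$ for word length in a finitely
generated group $H$. We write $f\preceq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some
$C$, and $f\sim g$ if $f\preceq g\preceq f$. The symbol $\asymp$ means equality
up to multiplicative constants.

\subsection{Dehn functions}
Let $H$ be a group with a finite generating set, and let $\Sigma$ be a finite set
of words that are trivial in $H$. Attach a $2$-cell to the Cayley graph at each
vertex for each word of $\Sigma$. For a $1$-cycle $c$, let $\FA(c)$ be the least
$\ell^1$-norm of an integral $2$-chain with boundary $c$. The group $H$ is of
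type $FP_2$ exactly when $\Sigma$ can be chosen so that all cycles bound. Then
$\FA_H(n)$ is the supremum of $\FA(c)$ over cycles of norm at most $n$, and up to
$\sim$ it is independent of the choices.

A \emph{loop} is a word $w$ that is trivial in $H$. It defines a cycle $[w]$
based at $1$, and we put $\FA(w)=\FA([w])$. The function $\FA_H$ is equivalent to
the superadditive function
\begin{equation}\label{eq:loops}
\overline{\FA}_H(n)=\max\Big\{\sum_i\FA(w_i) : w_i\text{ nonempty loops},\
\sum_i|w_i|\le n\Big\}.
\end{equation}
For these facts see \cite[\S2]{BKS}.

If $w$ and $w'$ represent the same element, the \emph{cost} of replacing $w$ by
$w'$ is $\FA(ww'^{-1})$. Costs are subadditive and do not change when the
replacement is made inside a longer word. Free reduction costs nothing, and
applying a relation from $\Sigma$ costs at most $1$. When proving upper bounds we
will enlarge $\Sigma$ finitely many times without comment.

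\subsection{Necessary conditions}

\begin{proposition}\label{prop:necessary}
If $H$ is finitely presented, then $\overline{\FA}_H$ is approximable, and either
$\FA_H\sim n$ or $\FA_H\succeq n^2$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be a finite set of defining relators, with normal closure $R$ in the
free group. A word $w$ is a loop with $\FA(w)\le m$ if and only if it is congruent
modulo $[R,R]$ to a product of at most $m$ conjugates of words in
$\Sigma^{\pm1}$. So the set of such pairs $(w,m)$ is recursively enumerable. Let
$a_s(w)$ be the least $m$ found for $w$ in $s$ steps, or $0$ if none has been
found. Then $a_s(w)$ increases at most once. Define $f_s(n)$ by
\eqref{eq:loops}, using $a_s$ and all nonempty words. This can increase only when
$a_s(w)$ increases for some $w$ with $|w|\le n$, and it is eventually equal to
$\overline{\FA}_H(n)$.

Next consider a geodesic triangle of perimeter at most $n$ in the Cayley graph.
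Suppose that a vertex $x$ on one side is at distance $\eta$ from the union of the
other two. Let $o$ be the initial vertex of that side, and put
$g_1=\max(0,\eta-d(x,\cdot))$ and $g_2=d(o,\cdot)$. Consider the $1$-cochain whose
value on an edge from $p$ to $p'$ is
$\frac12(g_1(p)+g_1(p'))(g_2(p')-g_2(p))$. Its value on the triangle is $\eta^2$,
and its coboundary is bounded in terms of $\Sigma$ because $g_1$ and $g_2$ are
$1$-Lipschitz. Hence $\eta^2\le C\FA_H(n)$.

If $\FA_H\not\succeq n^2$, then $\FA_H(n_i)=o(n_i^2)$ along a sequence
$n_i\to\infty$. Triangles of perimeter at most $n_i$ are then $\eta_i$-slim with
$1\le\eta_i=o(n_i)$, so an asymptotic cone with scaling factors
$\sqrt{\eta_in_i}$ is an $\R$-tree. By a theorem of Kapovich and Kleiner
\cite[Thm.~8.1]{OOS}, a finitely presented group with such a cone is hyperbolic,
and so $\FA_H\sim n$.
\end{proof}

\subsection{Length functions}
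Let $P$ be a group with a finite generating set $S_P$, and let $\mu_u\in P$ be
elements indexed by a set $D$ of nonempty binary words. Give the elements of
$S_P^{\pm1}$ weight $1$, give $\mu_u^{\pm1}$ weight $|u|$, and let $\ell(p)$ be
the least total weight of a product of these elements equal to $p$. The following
lemma is a form of Olshanskii's results on length functions; see
\cite[\S1.3]{OS}.

\begin{lemma}\label{lem:length}
The group $P$ embeds in a finitely generated group $A_0$ so that
$|p|_{A_0}\asymp\ell(p)$ for $p\in P$. If $P$ is recursively presented and there
is an algorithm listing the $u\in D$ together with words for the $\mu_u$, then
$A_0$ can be taken finitely presented.
\end{lemma}

\begin{proof}
Regard binary words as positive words in a free group $F_2$. Let $A_0$ be the
quotient of $P*F_2*\langle h\rangle*\langle s\rangle$ by the relations
$\mu_u=[u^{-1}h^{|u|}u,s]$ for $u\in D$. Clearly $|p|_{A_0}=O(\ell(p))$.

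For $g\in F_2$ and $n\in\Z$, let $l(g)=\max(1,|g|)$, and let $\nu(n,g)$ be $\mu_g$
if $g\in D$ and $n\ge0$, and $1$ otherwise. Consider the quadruples $(p,n,g,j)$
with $p\in P$ and $j\in\{0,\dots,l(g)-1\}$. Let $P$ multiply $p$ on the left when
$n=0$ and $g=1$. Let $F_2$ multiply $g$ on the left when $j=0$, and let $s$ add
$1$ to $n$ when $g=1$. These elements fix all other quadruples. Let $h$ add $1$
to $j$, where $(p,n,g,l(g))$ is read as $(\nu(n,g)p,n,g,0)$.

Then $u^{-1}h^{|u|}u$ preserves the set $\{g=1\}$ and acts there by
$p\mapsto\nu(n,u)p$. Its commutator with $s$ therefore acts as $\mu_u$, so we have
an action of $A_0$. Each generator changes the function
\[
\ell(p)+\frac{j}{l(g)}\big(\ell(\nu(n,g)p)-\ell(p)\big)
\]
by at most $1$. Hence $P$ embeds and $\ell(p)\le|p|_{A_0}$.

Under the extra hypotheses $A_0$ is recursively presented. Every finitely
generated, recursively presented group is an undistorted subgroup of a finitely
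presented group \cite{Ol97}, and we replace $A_0$ by such a group.
\end{proof}

\section{Main Theorem}\label{sec:main}

To see the idea of the construction, suppose that $G$ has quadratic homological
Dehn function and contains a Heisenberg group whose center
$\langle z\rangle$, $z=[a,\zeta]$, is central in $G$. Let $w$ be a word of length
$n$ that represents $z^{k^2}$. In $G/\langle z\rangle$ this word is a loop. Each
$2$-cell accounts for a bounded power of $z$, so any filling has area at least a
constant times $k^2$. On the other hand, we can replace $w$ by $[a^k,\zeta^k]$ at
cost $O((n+k)^2)$ and then fill with $k^2$ cells. So the homological Dehn function
of the quotient is governed by the distortion of $\langle z\rangle$.

To reach all approximable functions we must also be able to lower the area of a
loop after it has been assigned. For this reason we use a module over a free
group in place of $\langle z\rangle$.

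\begin{theorem}\label{thm:embed}
Let $Q$ be a finitely generated free group, let $M$ be a finitely generated
$\Z Q$-module, and let $P=M\rtimes Q$. Let $A$ be a finitely generated group
containing $P$, with a retraction $r:A\to Q$ such that $r(M)=1$. Then there is a
finitely generated group $G$ containing $P$, with a retraction $r:G\to Q$, such
that:
\begin{enumerate}
\item $g\mu g^{-1}=r(g)\mu r(g)^{-1}$ for all $g\in G$ and $\mu\in M$;
\item $|\mu|_G\asymp|\mu|_A$ for $\mu\in M$;
\item $G$ contains a copy of $A$ that meets $M$ trivially;
\item $G$ is of type $FP_2$ and $\FA_G\preceq n^2$.
\end{enumerate}
If $A$ is finitely presented, then so is $G$.
\end{theorem}

We prove this in Secs.~\ref{sec:model}--\ref{sec:quadratic}. In
Secs.~\ref{sec:upper} and \ref{sec:lower} we deduce the following realization
theorem. Let $\cE$ be a set of pairs $(u,k)$, where $u$ is a nonempty binary word
and $k$ is a positive integer. Let $D$ be the set of words that occur, and put
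\[
\kappa(u)=\min\{k:(u,k)\in\cE\},\qquad
f_\cE(n)=n^2+n\max_{u\in D,\ |u|\le n}\frac{\kappa(u)^2}{|u|},
\]
where an empty maximum is $0$.

\begin{theorem}\label{thm:main}
For every such $\cE$ and every finitely generated group $B$, there is a group $H$
of type $FP_2$ containing $B$ with $\FA_H\sim f_\cE$. If $\cE$ is recursively
enumerable and $B$ is finitely presented, then $H$ can be taken finitely
presented.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:fp} and \ref{thm:FP2}]
Proposition~\ref{prop:necessary} gives one direction of Theorem~\ref{thm:fp}, and
free groups realize the linear function. Let $f\succeq n^2$ be superadditive.

Suppose that $f$ is approximable, with $C$ a positive integer. When $f_s(m)$
increases for the $j$th time, declare the $j$th binary word of length $Cm$ to be
active from then on. At each stage $s$, put $(u,1+\lfloor\sqrt{f_s(m)}\rfloor)$
into $\cE$ for each active $u$ of length $Cm$. The set $\cE$ is recursively
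enumerable. We have $\kappa(u)\le1+\lfloor\sqrt{f(m)}\rfloor$ for all $u\in D$ of
length $Cm$, with equality for the last one to become active, which exists if
$f(m)>0$. For arbitrary $f$, we get the same properties with $C=1$ by letting
$\cE$ consist of the pairs $(0^m,1+\lfloor\sqrt{f(m)}\rfloor)$.

In both cases $f(m)\le f_\cE(Cm)$. Superadditivity gives $nf(m)/m\le2f(n)$ for
$m\le n$, so $f_\cE(n)\le n^2+2n+4f(n)$. Thus $f_\cE\sim f$, and
Theorem~\ref{thm:main} applies. Finally, exponents in $(1,2)$ do not occur for
groups of type $FP_2$, since a subquadratic homological Dehn function is linear
\cite[Thm.~7.10]{BKS}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:different}]
The functions $\lceil n^\alpha\rceil-1$ and $\lfloor n^\alpha\rfloor$, for
$n\ge1$, are superadditive. Substituting the terms of the sequence for $\alpha$
shows that the first is approximable if the sequence increases, and the second if
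it decreases. For the last claim take $\alpha=2+\sum_{j\in J}2^{-j}$, where $J$ is
recursively enumerable but not recursive. This number is not computable, so
$n^\alpha$ is not equivalent to a Dehn function \cite{SBR}.
\end{proof}

\section{Constructing a permutation group}\label{sec:model}

Fix $Q,M,P,A,r$ as in Theorem~\ref{thm:embed}. Choose finite generating sets
$S_Q\subset S_P\subset S_A$ so that $S_Q$ is a basis of $Q$,
$S_P\setminus S_Q\subset M$, and $S_A\setminus S_Q\subset\ker r$. In this section
we construct a large permutation group $\Gamma\supset P$ with a length function
and two endomorphisms $\phi$ and $\gamma$. We will define $G$ using relations that
hold in $\Gamma$, and the length function will show that these relations create
no shortcuts in $M$.

\subsection{Lists}
Let $\cL$ be the set of nonempty finite lists of elements of $A$, modulo the
identifications
\begin{equation}\label{eq:ident}
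(a_1,\dots,a_k)=(a_1\mu_1,\dots,a_k\mu_k),\qquad
\mu_i\in M,\quad \mu_1\cdots\mu_k=1.
\end{equation}
The group $M$ acts on $\cL$ by multiplying any one entry on the right. We define a
pseudometric $d$ on $\cL$ as the least total length of a sequence of moves of the
following kinds:
\begin{itemize}
\item multiply one entry on the left by an element of $S_A^{\pm1}$ (length $1$);
\item immediately before an entry $a$, insert or delete an entry equal to $1$ or
to $r(a)$ (length $0$).
\end{itemize}
Write $(a,x)$ for the list $x$ with $a$ put in front. The map $x\mapsto(a,x)$ is
$M$-equivariant and $1$-Lipschitz.

\begin{lemma}\label{lem:lists}
For $\mu\in M$ we have $|\mu|_A\le4\,d((1),(\mu))$.
\end{lemma}

\begin{proof}
Take a sequence of moves and identifications from $(1)$ to $(\mu)$, of total
length $n$, and follow each entry through it. The original entry, numbered $0$,
always stands last and is never deleted. Every other entry $i$ is created with a
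value $q_i\in Q$ and deleted with a value $q_i'\in Q$. Altogether entry $i$ is
multiplied on the left by some $u_i\in A$ and on the right by some $\nu_i\in M$,
where $\sum|u_i|_A\le n$ and $\prod\nu_i=1$. So $u_0\nu_0=\mu$, and
$u_iq_i\nu_i=q_i'=r(u_i)q_i$ for $i\ge1$. Put $\lambda_i=r(u_i)^{-1}u_i$. Then
$|\lambda_i|_A\le2|u_i|_A$ and $\nu_i^{-1}=q_i^{-1}\lambda_iq_i$, so
\[
\mu=u_0\prod_{i\ge1}q_i^{-1}\lambda_iq_i,
\]
with the factors in any order.

The images under $r$ of all values taken by the entries lie in a connected
subgraph of the left Cayley graph of $Q$ which contains $1$ and has at most $n$
edges. Order the $q_i$ along a closed tour of this subgraph of length at most
$2n$. After cancellation, the conjugating elements contribute at most $2n$ to the
length of the product.
\end{proof}

\subsection{Placed sets}
A \emph{placed set} is a right $M$-set $Z$ with an $M$-equivariant map $\pos$ from
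$Z$ to the finite subsets of $\cL$. We compare positions by Hausdorff distance,
the empty set being at distance $0$ from itself and $\infty$ from other sets. The
\emph{displacement} of a map $f$ between placed sets is
$\|f\|=\sup_zd(\pos z,\pos f(z))$. An \emph{embedding} is an injective $M$-map of
displacement $0$, and an \emph{isomorphism} is a bijective embedding.

For a group $V$, a \emph{$V$-set} will mean a placed set on which $V$ acts on the
left by $M$-maps, and embeddings of $V$-sets are required to be equivariant.
\emph{Two $V$-sets that embed in each other are isomorphic.} Indeed, the bijection
in the usual proof of the Cantor--Bernstein theorem is equivariant, and at each
point it agrees with one embedding or with the inverse of the other.

Define the set $T(Z)$ of \emph{terms} over $Z$ inductively. Each element of $Z$,
regarded as an indivisible symbol, is a term. A finite set of terms is a term, and
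its position is the union of their positions. If $x$ is a term and $a\in A$, then
the formal expression $a*x$ is a term, with position $\{(a,l):l\in\pos x\}$. Maps
and actions extend from $Z$ to $T(Z)$ by acting on the symbols, and this does not
increase displacement. Note that $x\mapsto1*x$ is an embedding.

We code natural numbers and tuples by finite sets as usual. Numbers have empty
position and are fixed by all actions. Thus $T(Z)$ contains $Z\times\N$, the
powers $Z^k$, and the sets $B*Z=\{b*z:b\in B,\ z\in Z\}$ for $B\subset A$.
Moreover $T(T(Z))$ embeds in $T(Z)$, equivariantly for any action on $Z$. The
embedding $\iota$ sends a symbol $x\in T(Z)$ to $(0,x)$, a set $E$ to
$(1,\{\iota y:y\in E\})$, and $a*y$ to $(2,a*\iota y)$.

\subsection{The group $\Gamma$}
Regard $M$ as a placed set with $\pos\mu=\{(\mu)\}$, and let
\[
X=T(M),\qquad Y=Q*X.
\]
By the preceding remarks, $T(X)$ and $X\times\N$ are isomorphic to $X$. Let
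$\Gamma$ be the group of $M$-equivariant permutations $v$ of $Y$ such that
$\|v\|<\infty$ and, for some $r(v)\in Q$, we have $v(q*X)=r(v)q*X$ for all $q$.
Then $r:\Gamma\to Q$ is a homomorphism, and displacement is symmetric and
subadditive.

Let $A*_MX$ be the quotient of $A*X$ by the identifications $a\mu*x=a*(x\mu)$ for
$\mu\in M$. This is a placed set, and $a\in A$ acts on it by left multiplication
with displacement at most $|a|_A$. Its subset $P*_MX$ is identified with $Y$, and
in this way $P$ becomes a subgroup of $\Gamma$. An element $\mu\in M$ acts on
$q*X$ as the right action of $q^{-1}\mu q$. It follows that
\begin{equation}\label{eq:normal}
v\mu v^{-1}=r(v)\mu r(v)^{-1}\qquad(v\in\Gamma,\ \mu\in M).
\end{equation}
The point $1*1$ has position $\{(1,1)\}$, and its image under $\mu$ has position
$\{(1,\mu)\}$. So Lemma~\ref{lem:lists} gives
\begin{equation}\label{eq:undist}
|\mu|_A\le4\|\mu\|.
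\end{equation}

Let $\cC$ be the automorphism group of the placed set $X$. It acts on $Y$ by
$q*x\mapsto q*cx$, and so becomes a subgroup of $\ker r$ that centralizes $Q$.
More generally, let $W$ be a $V$-set on which each element of $V$ has finite
displacement, and suppose that $W\cong X$ as a placed set. Identifying $W$ with
$X$ gives a homomorphism
\[
\beta_W:V\to\Gamma,\qquad\beta_W(v)(q*x)=q*vx.
\]
Its image lies in $\ker r$ and centralizes $Q$. Up to conjugation by $\cC$, it
depends only on the isomorphism type of the $V$-set $W$.

We use two instances of this construction. Letting $\Gamma$ and $A$ act trivially
on the summands $X$, put
\[
\cU=T(Y\sqcup X),\qquad\cW=\big((A*_MX)\sqcup X\big)\times\N.
\]
As placed sets, both contain $X$ and embed in $X$. Define
\[
\gamma=\beta_{\cU}:\Gamma\to\Gamma,\qquad\alpha=\beta_{\cW}:A\to\Gamma.
\]
Also fix an isomorphism $X\times\N\cong X$. It identifies $Y$ with $Y\times\N$ as
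a $P$-set, and we call the sets $Y\times\{n\}$ \emph{sheets}. Let $\phi(v)$ act as
$v$ on every sheet. Then $\phi$ is an injective endomorphism of $\Gamma$ that
fixes $P$ pointwise and preserves both $r$ and displacement.

\subsection{Relations in $\Gamma$}
Call a $\Gamma$-set \emph{small} if it embeds in $\cU$. Smallness is preserved by
$T$, by passing to invariant subsets, and by countable disjoint unions; hence also
by finite products. A small set stays small if its action is replaced by the
trivial one, since it then embeds in $X$. A small set that contains a copy of
$\cU$ is isomorphic to $\cU$.

\begin{lemma}\label{lem:conj}
The endomorphism $\phi^2$ is conjugate to $\phi$, and $\phi\gamma$, $\gamma\phi$
and $\gamma^2$ are conjugate to $\gamma$, in each case by an element of $\cC$.
\end{lemma}

\begin{proof}
The first conjugacy is induced by a bijection $\N\times\N\to\N$. Next,
$\phi\gamma=\beta_{\cU\times\N}$ and $\cU\times\N\cong\cU$. Finally $\gamma\phi$
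and $\gamma^2$ have the form $\beta_{T(Z\sqcup X)}$, with $Z=Y\times\N$ and
$Z=Q*\cU\subset T(\cU)$ respectively. In both cases $Z$ is small and contains a
copy of $Y$, so $T(Z\sqcup X)\cong\cU$.
\end{proof}

The next lemma will let us express $\phi$ in terms of $\gamma$, and on $P$ also in
terms of $\alpha$. Part (b) is a version of the rope trick from the proof of
Higman's embedding theorem.

\begin{lemma}\label{lem:sheets}
Let $(V,\beta)$ be $(\Gamma,\gamma)$ or $(P,\alpha|_P)$. For distinct
$i,j\in\{1,2,3\}$ there are homomorphisms $\psi_i,\rho_{ij}:V\to\Gamma$ and
elements $c_{ij}\in\ker r$, with $\rho_{ij}$ conjugate to $\beta$ by an element of
$\cC$, such that:
\begin{enumerate}
\item[(a)] $\psi_i$ fixes $Q$ pointwise, and
$\phi(v)=\psi_1(v)\psi_2(v)\psi_3(v)$ if $r(v)=1$;
\item[(b)] $\rho_{ij}(V)$ commutes with $\psi_i(V)$, and
$\psi_i(v)\rho_{ij}(v)=c_{ij}\,r(v)\rho_{ij}(v)\,c_{ij}^{-1}$;
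\item[(c)] $\langle c_{ij},\rho_{ij}(V)\rangle$ commutes with
$\langle c_{ji},\rho_{ji}(V)\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be $\cU$ or $\cW$ respectively. In both cases the $V$-set
$W'=(Y\sqcup X\sqcup W)\times\N$ embeds in $W$, where the action on $X$ is trivial.

Partition $\N$ into infinite sets $J_1,J_2,J_3$. Let $\psi_i(v)$ act as $v$ on the
sheets numbered by $J_i$ and as $r(v)$ on the others. This gives (a). For
$\{i,j,k\}=\{1,2,3\}$ choose distinct $n_{ij},n_{ji}\in J_k$. Let $\rho_{ij}(v)$
act as $\beta(v)$ on sheet $n_{ij}$ and trivially on the others. It commutes with
$\psi_i(V)$, and it is conjugate to $\beta$ because $W\sqcup(X\times\N)\cong W$.

Let $Z=Y\times(J_i\cup\{n_{ij}\})$. The two actions
$v\mapsto\psi_i(v)\rho_{ij}(v)$ and $v\mapsto r(v)\rho_{ij}(v)$ agree outside $Z$.
For a $V$-set $E$, let $\widehat E$ denote $Q*E$ with the action
$v(q*x)=r(v)q*vx$. Under either action, sheet $n_{ij}$ is $\widehat W$, and each
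other sheet of $Z$ is $Y$ or $\widehat X$. Now $Y$ embeds in $\widehat Y$ by
sending $y\in q*X$ to $q*y$; the displacement is $0$ because repeating the entry
$q$ is a move of length $0$. So under either action $Z$ contains $\widehat W$ and
embeds in $\widehat{W'}$, hence in $\widehat W$.

All these embeddings preserve the $Q$-coordinate. By the Cantor--Bernstein
argument, the two actions on $Z$ are intertwined by an automorphism of $Z$ that
preserves the $Q$-coordinate. Extend it by the identity to get $c_{ij}$. This
proves (b), and (c) holds because the two groups have disjoint supports.
\end{proof}

\section{Finite presentability}\label{sec:presentation}

In this section we define $G$ and prove all of Theorem~\ref{thm:embed} except
(4). We first construct a group $U\to\Gamma$ to which $\phi$ and $\gamma$ lift.

Let $\cC_0\subset\cC$ be a finite set containing the conjugating elements in
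Lemmas~\ref{lem:conj} and \ref{lem:sheets}, and the finitely many elements of
$\cC$ that appear in the proof of Lemma~\ref{lem:gamma} below. The latter are
defined in terms of $\Gamma$ alone. Let $S_1$ consist of $\cC_0$, the elements of
$\alpha(S_A)$, and the $c_{ij}$ from both cases of Lemma~\ref{lem:sheets}. Put
$S_0=S_P\sqcup S_1$. Let $\mathcal F$ be the free group on the symbols $s$,
$\phi s$, $\gamma s$ for $s\in S_0$, with its evident map to $\Gamma$.

For $\xi,\eta\in\{\phi,\gamma\}$, let $\xi\cdot\eta$ be $\phi$ if $\xi=\eta=\phi$
and $\gamma$ otherwise. Lemma~\ref{lem:conj} provides $\tau_{\xi\eta}\in\cC_0$
with
\begin{equation}\label{eq:conj}
\xi(\eta(v))=\tau_{\xi\eta}\,(\xi\cdot\eta)(v)\,\tau_{\xi\eta}^{-1}.
\end{equation}
We can therefore lift $\xi$ to $\mathcal F$ by $s\mapsto\xi s$ and
$\eta s\mapsto\tau_{\xi\eta}\,((\xi\cdot\eta)s)\,\tau_{\xi\eta}^{-1}$. Define
\[
U=\mathcal F/\langle\!\langle R\cup\phi(R)\cup\gamma(R)\rangle\!\rangle,
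\]
where $R$ consists of defining relators of $A$, written in the letters
$\alpha(S_A)$, and a finite set of further words that are trivial in $\Gamma$. To
\emph{impose} a relation is to include it in this finite set. We will impose
finitely many relations in this section and the next, all true in $\Gamma$. Thus
$U$ maps to $\Gamma$, and $U$ is finitely presented if $A$ is.

Impose \eqref{eq:conj} for each generator $v$ of $\mathcal F$. It then holds in
$U$ for every word $v$. Applying it to $v\in R$ shows that $\phi$ and $\gamma$
descend to endomorphisms of $U$. Impose also $\phi s=s$ for $s\in S_P$. Then $U$
is generated by
\[
S=S_P\cup S_K,\qquad\text{where}\quad S_K=S_1\cup\phi S_1\cup\gamma S_0,
\]
and $r(s)=1$ for all $s\in S\setminus S_Q$. We apply homomorphisms to words by
substituting a fixed word for each letter, and we take $\phi(s)$ to be the word
$s$ when $s\in S_P$.

Consider either case of Lemma~\ref{lem:sheets}. Let $S'=S$ in the first case and
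$S'=S_P$ in the second. For $s\in S'$ we represent $\rho_{ij}(s)$ by the
appropriate conjugate of the word $\beta(s)$. Write $c_i=c_{i,i+1}$ and
$\rho_i=\rho_{i,i+1}$, with indices modulo $3$.

\begin{lemma}\label{lem:transfer}
There is a finite set of relations, true in $\Gamma$, with the following
property. If $w$ is a word in $S'$ and $r(w)=1$, then $\phi(w)$ can be transformed
into
\[
[c_1,\rho_1(w)]\,[c_2,\rho_2(w)]\,[c_3,\rho_3(w)]
\]
by $O(|w|^2)$ applications of these relations.
\end{lemma}

\begin{proof}
Represent $\psi_i(s)$ by the word $s$ if $s\in S_Q$, and by $[c_i,\rho_i(s)]$
otherwise. Our relations are the instances of (a), (b) and (c) for letters of
$S'$ and their inverses. Let $e(w)$ be the word obtained from $w$ by deleting the
letters outside $S_Q^{\pm1}$; it freely reduces to $r(w)$.

By (b), we can transform $\psi_i(w)\rho_{ij}(w)$ into
$c_{ij}e(w)\rho_{ij}(w)c_{ij}^{-1}$ in $O(|w|^2)$ steps. So if $r(w)=1$, we can
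transform $\psi_i(w)$ into $[c_{ij},\rho_{ij}(w)]$ in $O(|w|^2)$ steps. By (c), if
$r(w)=r(w')=1$ and $i\ne j$, we can then commute $\psi_i(w)$ with $\psi_j(w')$ in
$O((|w|+|w'|)^2)$ steps.

For an arbitrary word $w$ in $S'$, put $w^\circ=we(w)^{-1}$ and
\[
\Psi(w)=\psi_1(w^\circ)\psi_2(w^\circ)\psi_3(w^\circ)e(w).
\]
Let $\theta(n)$ be the number of steps needed to transform $\phi(w)$ into
$\Psi(w)$ whenever $|w|\le n$. By (a), $\theta(1)$ is finite. If $w=w_1w_2$, let
$y=e(w_1)w_2^\circ e(w_1)^{-1}$. In the free group we have $w^\circ=w_1^\circ y$
and
\[
\Psi(w_1)\Psi(w_2)=\psi_1(w_1^\circ)\psi_2(w_1^\circ)\psi_3(w_1^\circ)\,
\psi_1(y)\psi_2(y)\psi_3(y)\,e(w).
\]
Three commutations of the above kind turn this into $\Psi(w)$. Hence
$\theta(2n)\le2\theta(n)+O(n^2)$, so $\theta(n)=O(n^2)$. When $r(w)=1$, the word
$\Psi(w)$ is freely equal to $\psi_1(w)\psi_2(w)\psi_3(w)$, and the lemma follows.
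\end{proof}

We impose these relations, in both cases.

\begin{lemma}\label{lem:U}
The set $S_P$ generates a copy of $P$ in $U$, and $|\mu|_U=O(|\mu|_A)$ for
$\mu\in M$. After finitely many further relations are imposed, $S_K$ centralizes
$M$.
\end{lemma}

\begin{proof}
Let $w$ be a word in $S_P$ that represents $\mu\in M$ in $P$. The second case of
Lemma~\ref{lem:transfer} expresses $w=\phi(w)$ in $U$ as a product of six
conjugates of $\alpha(w)^{\pm1}$ by fixed elements. Since the relators of $A$ lie
in $R$, the element $\alpha(w)$ has length at most $|\mu|_A$. In particular $w=1$
in $U$ if $\mu=1$, so we have a homomorphism $P\to U$. It is injective because
$P\subset\Gamma$. This proves the first sentence.

Let $K=\langle S_K\rangle$. We claim that in $\Gamma$ the group $Q$ normalizes
$K$. The groups $\cC$, $\alpha(A)$ and $\gamma(\Gamma)$ centralize $Q$, and so do
their images under $\phi$. It remains to consider $c=c_{ij}$ and $\phi(c)$. Write
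$\rho=\rho_{ij}$ and let $q\in Q$. By (a) and (b), $c$ commutes with $\rho(q)q$,
so
\[
qcq^{-1}=\rho(q)^{-1}c\rho(q),\qquad
q\phi(c)q^{-1}=\phi(\rho(q))^{-1}\phi(c)\phi(\rho(q)).
\]
Here $\rho(q)\in K$, and $\phi(\rho(q))\in K$ as well, using \eqref{eq:conj} when
$\beta=\gamma$. This proves the claim.

Impose relations expressing $qsq^{-1}$ as a word in $S_K$, for $q\in S_Q^{\pm1}$
and $s\in S_K$. By \eqref{eq:normal} we may also impose that $S_K$ commutes with
$S_P\setminus S_Q$. In $U$, the group $K$ then commutes with all $Q$-conjugates of
$S_P\setminus S_Q$, and these generate $M$.
\end{proof}

Now define
\[
G=\langle U,t\mid tut^{-1}=\phi(u)\text{ for }u\in U\rangle,
\]
and extend $r$ by $r(t)=1$. This group is finitely presented if $A$ is. It maps to
the ascending HNN extension of $\Gamma$ along $\phi$, which contains $\Gamma$.
Hence $P$ embeds in $G$. Since $t$ and $S_K$ centralize $M$,
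Theorem~\ref{thm:embed}(1) holds.

Suppose that $\mu\in M$ is represented by a word of length $n$ in $G$. Then
$\mu=t^n\mu t^{-n}$ is a product of at most $n$ elements $\phi^j(s)^{\pm1}$ with
$s\in S$ and $j\ge0$. This equation holds in $\Gamma$, where $\phi$ preserves
displacement, so $\|\mu\|=O(n)$. With \eqref{eq:undist} and Lemma~\ref{lem:U},
this gives (2).

Finally, suppose that $\alpha(a)=\mu\in M$ in $G$, and hence in $\Gamma$. The
action of $A$ on $\cW$ is faithful and fixes a point whose $M$-orbit is free.
Therefore $\mu=1$ and $a=1$, which gives (3).

\section{Quadratic fillings in $G$}\label{sec:quadratic}

In this section we prove Theorem~\ref{thm:embed}(4). We first fill the loops
$\gamma(w)$, where $w$ is a loop in $U$, then all loops in $G$ that avoid $t$, and
finally arbitrary loops.

\begin{lemma}\label{lem:gamma}
After finitely many further relations are imposed, there is a finite set $\Sigma$
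of relations of $U$ such that $\FA(\gamma(w))=O(|w|^2)$ for all loops $w$ in $U$.
\end{lemma}

\begin{proof}
Consider families $(c_w)$ of $1$-cycles in the Cayley graph of $U$, indexed by the
loops $w$. Call a family \emph{negligible} if $\FA(c_w)=O(|w|^2)$ for some finite
$\Sigma$. The families modulo the negligible ones form a $\Z U$-module. An
endomorphism $\rho$ of $U$ determines an element $m(\rho)$ of this module, namely
the class of $([\rho(w)])$. We have the rules
\begin{equation}\label{eq:rules}
m(g\rho g^{-1})=g\,m(\rho),\qquad m(\rho\times\rho')=m(\rho)+m(\rho'),
\end{equation}
where $\rho\times\rho'$ is the pointwise product of two endomorphisms with
commuting images. Indeed, changing the words chosen for the $\rho(s)$ costs
$O(|w|)$, and sorting $(\rho\times\rho')(w)$ into the product of the loops
$\rho(w)$ and $\rho'(w)$ costs $O(|w|^2)$. In particular $g$ fixes $m(\rho)$ if it
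commutes with the image of $\rho$. We must show that $m(\gamma)=0$.

Let $L=L_0\oplus L_1\oplus L_2\oplus L_3$ be a vector space over $\mathbb F_2$,
where $L_0$ and $L_2$ have basis $\cU$, and $L_1$ and $L_3$ have basis $\cU^3$.
Vectors are finite sets of basis elements, so $L$ is a placed set. It contains $X$
and embeds in $X$, and we fix an isomorphism $L\cong X$.

Below we use finitely many actions of $\Gamma$ on the basis of $L$. Each is small
and contains a copy of $\cU$, so the same is true of the induced action on $L$.
The resulting endomorphism of $\Gamma$ is therefore $g\gamma g^{-1}$ for some
$g\in\cC$. We put $g$ in $\cC_0$ and lift the endomorphism to $U$ by the same
formula. The automorphisms of $L$ named below also go in $\cC_0$. We will use
finitely many relations among these automorphisms, and finitely many conjugacy,
commutation and product identities among the endomorphisms. An identity of the
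latter kinds holds in $U$ as soon as it holds on generators, so all of them can be
imposed.

Define linear maps $\Delta$ and $\nabla$ by $\Delta x=(x,x,x)$ and
$\nabla(x,x,x)=x$, with $\nabla=0$ on the other elements of $\cU^3$. We use the
elementary matrices $e_{ij}=1+E_{ij}$, where $E_{ij}:L_j\to L_i$ is given by
\[
E_{01}=E_{03}=\nabla,\qquad E_{12}=E_{32}=\Delta,\qquad
E_{13}=E_{02}=E_{20}=\mathrm{id}.
\]
Each $e_{ij}$ is an $M$-equivariant involution with
$\pos(e_{ij}x)\subset\pos x$, so it preserves positions and lies in $\cC$. The
elements $e_{ij}$ and $e_{kl}$ commute if $j\ne k$ and $l\ne i$, and
\begin{equation}\label{eq:steinberg}
e_{ij}e_{jk}=e_{ik}e_{jk}e_{ij}\qquad
\text{for }(i,j,k)=(1,3,2),\ (0,1,3),\ (0,1,2).
\end{equation}

\emph{Step 1.} For nonempty $I\subset\{1,2,3\}$, let $\rho^I$ be the action of
$\Gamma$ on the coordinates of $\cU^3$ numbered by $I$. For $i=1,3$, let $m_i^I$
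be the class given by letting $\Gamma$ act through $\rho^I$ on $L_i$ and trivially
on the other summands. Put $n_i=(1-e_{i2})m_i^I$. The elements $e_{03},e_{32}$ fix
$m_1^I$, the elements $e_{01},e_{12}$ fix $m_3^I$, and $e_{13}$ fixes
$m_1^I+m_3^I$. By \eqref{eq:steinberg},
\[
e_{13}n_3=e_{13}(1-e_{32})(m_1^I+m_3^I)=(1-e_{12}e_{32})(m_1^I+m_3^I)=n_1+n_3.
\]
Also $e_{01}$ fixes $n_3$ and $e_{03}$ fixes $n_1$. Applying
$e_{01}e_{13}=e_{03}e_{13}e_{01}$ to $n_3$ therefore gives
$e_{01}n_1+n_3=n_1+e_{03}n_3$. So we may define
\begin{equation}\label{eq:corner}
d^I=(1-e_{01})(1-e_{12})m_1^I=(1-e_{03})(1-e_{32})m_3^I.
\end{equation}

\emph{Step 2.} Suppose that an automorphism $\pi$ of the placed set $\cU^3$ fixes
the diagonal pointwise and conjugates $\rho^I$ to $\rho^J$. Let $\pi$ act on $L_1$
only. It commutes with $e_{01}$ and $e_{12}$, so the first expression in
\eqref{eq:corner} gives $\pi d^I=d^J$. The second gives $\pi d^I=d^I$. Thus
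$d^I=d^J$.

Permuting coordinates, we find $d^{\{1\}}=d^{\{2\}}=d^{\{3\}}$. There is also such
a $\pi$ for $I=\{1\}$ and $J=\{2,3\}$. On triples whose last two coordinates
agree, let $\pi(x,y,y)=(y,x,x)$. The remaining triples form a small set under
either action, and this set contains a copy of $\cU$, by $x\mapsto(x,0,1)$ for
$\rho^I$ and by $x\mapsto(0,x,\{x\})$ for $\rho^J$. So the two actions on it are
isomorphic, and we use an isomorphism to complete $\pi$. By \eqref{eq:rules},
\[
d^{\{1\}}=d^{\{2,3\}}=d^{\{2\}}+d^{\{3\}}=2d^{\{1\}}.
\]
Hence $d^{\{1\}}=0$, and $d^{\{1,2,3\}}=3d^{\{1\}}=0$.

\emph{Step 3.} Let $m_0$, $m_2$ and $m_\Delta$ be the classes given by the
standard action of $\Gamma$ on the basis of $L_0$, on the basis of $L_2$, and on
the diagonal basis elements of $L_1$, with all other basis elements fixed in each
case. The action $\rho^{\{1,2,3\}}$ on $L_1$ is the product of its diagonal part
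and its off-diagonal part, and the latter commutes with $e_{12}$. Moreover
$e_{12}$ fixes $m_\Delta+m_2$ and $e_{01}$ fixes $m_2$. So
\[
0=d^{\{1,2,3\}}=(1-e_{01})(1-e_{12})m_\Delta
=-(1-e_{01})(1-e_{12})m_2=e_{12}(1-e_{02})m_2.
\]
Thus $e_{02}$ fixes $m_2$. It also fixes $m_0+m_2$, and hence $m_0$. The element
$\sigma=e_{02}e_{20}e_{02}$ interchanges $L_0$ and $L_2$, so it interchanges $m_0$
and $m_2$. Therefore $e_{20}=\sigma e_{02}\sigma^{-1}$ fixes $m_0$ and $m_2$. But
then $\sigma$ fixes them too, and so $m_0=m_2$.

\emph{Step 4.} Since $\cU\cong\cU\sqcup\cU$, there is an equivariant isomorphism
from the basis of $L_2$ onto its union with the diagonal of $L_1$. Extend it by
the identity on the basis of $L_0$. The remaining parts of the basis of $L$, in
the domain and in the range, are both isomorphic to $X$ as placed sets, so we can
extend further to an automorphism $\omega$ of $L$. Then $\omega m_0=m_0$ and
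$\omega m_2=m_2+m_\Delta$. Since $m_0=m_2$, we get $m_\Delta=0$. As $m_\Delta$ is a
translate of $m(\gamma)$, the lemma follows.
\end{proof}

The presentation of $U$ is now complete. Write $\tau=\tau_{\phi\phi}$, so that
$\phi^2(u)=\tau\phi(u)\tau^{-1}$ for $u\in U$. From now on, costs are measured in
$G$.

\begin{lemma}\label{lem:Uloops}
If $w$ is a word in $S$ that is trivial in $G$, then $\FA(w)=O(|w|^2)$.
\end{lemma}

\begin{proof}
The group $G$ is the semidirect product of $\varinjlim(U,\phi)$ with $\Z$, so
$\phi^j(w)=1$ in $U$ for some $j\ge1$. Since $\phi^j$ is conjugate to $\phi$, the
word $w'=\phi(w)$ is a loop in $U$. We replace $t^2wt^{-2}$ by $\phi(w')$ at linear
cost. By the first case of Lemma~\ref{lem:transfer}, we then replace $\phi(w')$ by
a product of six conjugates of $\gamma(w')^{\pm1}$ at quadratic cost.
Lemma~\ref{lem:gamma} fills these loops in $U$, and we map the fillings to $G$.
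\end{proof}

\begin{lemma}\label{lem:thompson}
If $w$ is a word in $S$ and $h\ge0$, then $t^{h+1}wt^{-h-1}$ can be replaced by
$\tau^h\phi(w)\tau^{-h}$ at cost $O((h+|w|)^2)$.
\end{lemma}

\begin{proof}
First replace $twt^{-1}$ by $\phi(w)$. We may now assume $h\ge1$. Put
$y_0=\tau^{-1}t$ and $y_j=t^{-j}y_0t^j$. The element $y_0$ centralizes $\phi(U)$,
and so does $y_1$, because $t\phi(U)t^{-1}\subset\phi(U)$. In particular $y_0$
commutes with $t\tau t^{-1}$ and $t^2\tau t^{-2}$. These two relations present
Thompson's group $F$ on the generators $t^{-1},\tau^{-1}$, and in $F$ the element
$y_0$ commutes with $t^j\tau t^{-j}$ for all $j\ge1$ \cite[\S3]{CFP}. So in $F$ we
have $y_0^{-1}y_jy_0=y_{j+1}$ for $j\ge1$, and
\[
\tau^{-h}t^h=y_0y_1\cdots y_{h-1}=y_0(y_1y_0^{-1})^{h-1}y_0^{h-1}.
\]
Call the last word $Z_h$. By Guba's theorem that $F$ has quadratic Dehn function
\cite{Guba}, we can replace $t^h$ by $\tau^hZ_h$ at cost $O(h^2)$, and similarly
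for $t^{-h}$. Commuting $Z_h$ past $\phi(w)$ costs $O(h|w|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}(4)]
Let $w$ be a word of length $n$ in $S\cup\{t\}$, with $t$-exponent sum $\epsilon$.
Let $w^\sharp$ be the result of substituting $\tau$ for $t$ and $\phi(s)$ for each
$s\in S$. Put
\[
\widetilde w=t^{n+1}wt^{-n-1-\epsilon},\qquad
\Phi(w)=\tau^nw^\sharp\tau^{-n-\epsilon}.
\]
Then $\Phi(w)$ is a word in $S$ of length $O(n)$. The word $\widetilde w$ is freely
equal to a product of words $t^{h+1}s^{\pm1}t^{-h-1}$ with $h\ge0$, and $\Phi(w)$
is freely equal to the corresponding product of words
$\tau^h\phi(s)^{\pm1}\tau^{-h}$. So the two are equal in $G$. Let $\theta(n)$ be
the largest cost of replacing $\widetilde w$ by $\Phi(w)$ for $|w|\le n$.

Suppose that $w=w_1w_2$, with lengths $n_i$ and exponent sums $\epsilon_i$. Then,
freely,
\[
\widetilde w=(t^{n_2}\widetilde w_1t^{-n_2})\,
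(t^{n_1+\epsilon_1}\widetilde w_2t^{-n_1-\epsilon_1}),
\]
and $n_1+\epsilon_1\ge0$. Replace each $\widetilde w_i$ by $\Phi(w_i)$.
Lemma~\ref{lem:thompson} turns the result into a word in $S$ of length $O(n)$, and
Lemma~\ref{lem:Uloops} turns that word into $\Phi(w)$, each at cost $O(n^2)$.
Hence $\theta(2n)\le2\theta(n)+O(n^2)$, so $\theta(n)=O(n^2)$.

If $w$ is a loop, then $\widetilde w$ is a conjugate of $w$, and
Lemma~\ref{lem:Uloops} fills $\Phi(w)$. Thus $\FA(w)=O(n^2)$. Only finitely many
relations have been used, so $G$ is of type $FP_2$, and $\FA_G\preceq n^2$ by
\eqref{eq:loops}.
\end{proof}

\section{Upper bound on the homological Dehn function of $H$}\label{sec:upper}

Let $\cE$ and $B$ be as in Theorem~\ref{thm:main}. We first construct $H$. Let $Q$
be free on $a,b_0,b_1,b_2$, and regard binary words as positive words in
$b_0,b_1$. For $(u,k)\in\cE$ let
\[
q_{u,k}=(b_0^kb_1u)\,b_2\,(b_0^kb_1u)^{-1}.
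\]
These are conjugates of $b_2$ by distinct elements of $\langle b_0,b_1\rangle$, so
together with $a$ they freely generate a subgroup $Q_0$ of $Q$. In the free module
$\Z Q\zeta$, put
\[
z=(a-1)\zeta,\qquad\mu_{u,k}=k(q_{u,k}-1)(a^k-1)\zeta.
\]
Let $M$ be the quotient of this module by the relations $\mu_{u,k}=\mu_{u,k'}$ for
$(u,k),(u,k')\in\cE$, and write $\mu_u$ for the common value. The group
$P=M\rtimes Q$ is generated by $S_P=S_Q\cup\{\zeta\}$, and in it
\[
z=[a,\zeta],\qquad\mu_u=[q_{u,k},[a^k,\zeta^k]].
\]
Let $N\subset M$ be the submodule generated by $z$. Since $\mu_{u,k}\in\Z Qz$, the
quotient $M/N$ is free abelian on the cosets $g\langle a\rangle$ in $Q$.

Let $\ell$ and $A_0$ be given by Lemma~\ref{lem:length} for the elements $\mu_u$.
Put $A=A_0\times Q\times B$, and embed $P$ by $p\mapsto(p,r(p),1)$. The second
projection gives a retraction onto the image of $Q$, and $|p|_A\asymp\ell(p)$. Let
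$G$ be the group from Theorem~\ref{thm:embed}. By part (1) of that theorem, $N$ is
the normal closure of $z$ in $G$. Define
\[
H=G/N.
\]
By part (3), $H$ contains $B$. If $\cE$ is recursively enumerable and $B$ is
finitely presented, then $A$, $G$ and $H$ can be taken finitely presented.

For the $2$-cells of $H$ we use those of $G$ together with $[a,\zeta]$. Fillings
in $G$ project to $H$. So two words of length $O(n)$ that are equal in $G$ can be
exchanged in $H$ at cost $O(n^2)$. By part (2), we can choose words $w_u$ of length
$O(|u|)$ representing $\mu_u$ in $G$. These are loops in $H$.

\begin{proposition}\label{prop:upper}
The group $H$ is of type $FP_2$, and $\FA_H\preceq f_\cE$.
\end{proposition}

\begin{proof}
The function $f_\cE(n)/n$ is nondecreasing, so $f_\cE$ is superadditive and it is
enough to fill loops.

We first fill $w_u$. Let $k=\kappa(u)$. Replacing $w_u$ by
$[q_{u,k},[a^k,\zeta^k]]$ costs $O((|u|+k)^2)$, and the new loop is filled by
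$2k^2$ cells. Hence $\FA(w_u)=O(f_\cE(|u|))$.

Next let $v$ be a word in $S_P$ that represents an element of $N$. We claim that
$\FA(v)=O(|v|^2)$. The letters of $v$ from $S_Q^{\pm1}$ trace a closed path in the
Cayley tree of $Q$, with image a subtree $\mathcal T$. The element represented by
$v$ is a sum of terms $\pm g\zeta$ with $g\in\mathcal T$, one for each letter
$\zeta^{\pm1}$. Let $I_1,\dots,I_m$ be the nonempty intersections of $\mathcal T$
with the lines $g\langle a\rangle$, and choose vertices $g_j\in I_j$. The terms
with $g\in I_j$ add up to $g_jv_jg_j^{-1}$, where $v_j$ is a word in $a,\zeta$
obtained by touring the segment $I_j$ and reading off those terms. Then
$\sum|v_j|\le2|v|$.

The exponent sum of $a$ in $v_j$ is zero. So is that of $\zeta$, because $v$
vanishes in $M/N$. Thus $v_j$ is a loop in $H$ with $\FA(v_j)\le|v_j|^2$. Let $v'$
be the label of a tour of $\mathcal T$, with each $v_j$ inserted at one visit to
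$g_j$. Then $v'=v$ in $G$ and $|v'|\le4|v|$, and in $H$ the cycle $[v']$ is a sum
of translates of the $[v_j]$. This proves the claim.

Finally let $w$ be any loop of length $n$ in $H$. In $G$ it represents some
$\mu\in N$, and $\ell(\mu)=O(n)$ by Theorem~\ref{thm:embed}(2). So at cost
$O(n^2)$ we can replace $w$ by a product of $O(n)$ letters of $S_P^{\pm1}$ and of
words $w_{u_i}^{\pm1}$ with $\sum|u_i|=O(n)$. Deleting the latter words costs
\[
\sum_iO(f_\cE(|u_i|))=O(f_\cE(Cn))
\]
for some constant $C$. What remains is a word of length $O(n)$ in $S_P$ that
represents an element of $N$, and the claim applies to it.
\end{proof}

\section{Lower bound on the homological Dehn function of $H$}\label{sec:lower}

The following proposition completes the proof of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:lower}
With $H$ as above, $\FA_H\succeq f_\cE$.
\end{proposition}

\begin{proof}
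A loop in $H$ represents an element of $N$ in $G$. Since $N$ is abelian, this
defines an $H$-equivariant homomorphism from the $1$-cycles of the Cayley graph of
$H$ to $N$. By Theorem~\ref{thm:embed}(1), the boundaries of $2$-cells are sent to
the $Q$-translates of finitely many elements of $N=\Z Qz$. Consequently there is a
constant $C$ with the following property. If $\Lambda:M\to\R$ is additive and
$|\Lambda(gz)|\le1$ for all $g\in Q$, then
\begin{equation}\label{eq:dual}
|\Lambda(\mu)|\le C\FA(w)\qquad\text{whenever $w$ represents $\mu\in N$ in $G$.}
\end{equation}

To construct such functionals, let $\chi:Q\to\Z$ be the exponent sum of $a$, and
let $\lambda:Q\to[0,1]$ satisfy $\lambda(ga)=\lambda(g)$ for all $g$. Define
$\Lambda$ on $\Z Q\zeta$ by $\Lambda(g\zeta)=\lambda(g)\chi(g)$. Then
\[
\Lambda(gz)=\lambda(g),\qquad
\Lambda(g\mu_{u,k})=k^2\big(\lambda(gq_{u,k})-\lambda(g)\big).
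\]
So $\Lambda$ descends to $M$ provided that, for each $g$ and $u$, the last
expression is the same for all $k$ with $(u,k)\in\cE$.

This condition holds for $\lambda=1$, and then $\Lambda([a^n,\zeta^n])=n^2$. By
\eqref{eq:dual}, $\FA_H\succeq n^2$.

Now fix $u_0\in D$. Put $\lambda(g)=\kappa(u_0)^2/k^2$ if $g\in Q_0$ and the
reduced word for $g$ in our basis of $Q_0$ begins with the positive letter
$q_{u_0,k}$. Put $\lambda(g)=0$ for all other $g\in Q$. The values lie in $[0,1]$
because $\kappa(u_0)$ is a minimum. If $x$ belongs to the basis of $Q_0$, then
$\lambda(gx)=\lambda(g)$ unless $g=1$ and $x$ is one of the $q_{u_0,k}$. So
$\lambda(ga)=\lambda(g)$ for all $g$, and $\Lambda(g\mu_{u,k})$ equals
$\kappa(u_0)^2$ if $(g,u)=(1,u_0)$ and $0$ otherwise. This is independent of $k$,
and \eqref{eq:dual} gives
\[
\FA(w_{u_0})\ge\kappa(u_0)^2/C.
\]

Choose $C'$ with $|w_u|\le C'|u|$ for all $u\in D$. If $|u|\le n$, then taking
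$\lfloor n/|u|\rfloor$ copies of $w_u$ in \eqref{eq:loops} gives
\[
\overline{\FA}_H(C'n)\ge\frac{n\,\kappa(u)^2}{2C|u|}.
\]
Together with the quadratic lower bound, this shows that $\FA_H\succeq f_\cE$.
\end{proof}

\end{document}
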